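\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\sH}{\mathscr H}
\newcommand{\sR}{\mathscr R}
\newcommand{\sO}{\mathscr O}
\newcommand{\sA}{\mathscr A}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\bt}{\mathbf t}
\newcommand{\one}{\mathbf 1}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
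\newcommand{\Rl}{R^{\mathrm{loc}}}
\newcommand{\lla}{\Bigl\langle\!\!\Bigl\langle}
\newcommand{\rra}{\Bigr\rangle\!\!\Bigr\rangle}
\newcommand{\la}{\langle\!\langle}
\newcommand{\ra}{\rangle\!\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}

\title[Polynomial structure via stable maps]{Polynomial structure of the
Gromov--Witten potentials of quintic $3$-folds via ordinary stable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We reprove, in every genus, that the Gromov--Witten potentials of the quintic
threefold lie in the Yamaguchi--Yau ring. The method is torus localization for
ordinary stable maps. Their target is the smooth total space of a family of Fano
hypersurfaces, which has the quintic as a fixed component.
\end{abstract}

\setcounter{section}{-1}
\setcounter{tocdepth}{1}
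\maketitle
{\small\tableofcontents}

\section{Introduction}

This paper gives a new proof of the theorem of Chang, Guo and Li \cite{CGL} that the
Gromov--Witten (GW) potentials of the quintic threefold lie in the five-generator ring
of Yamaguchi and Yau \cite{YY}. The proof needs no moduli of fields, no cosection
localization and no logarithmic geometry, and it does not assume the genus one mirror
theorem. Their place is taken by one explicit family of hypersurfaces.

Let $Q=(f(x)=0)\subset\PP^4$ be a smooth quintic, with hyperplane class $H$. Fix an even
integer $m\ge6$ and an integer $\ell\ge1$, and put $N=m\ell$. Take homogeneous
coordinates $x_1,\dots,x_5,y_{j,k}$ on $\PP^{N+4}$ and coordinates $s_j$ on $\bA^m$,
where $j\in\ZZ/m$ and $1\le k\le\ell$. Let $X\subset\PP^{N+4}\times\bA^m$ be the zero
locus of
\begin{equation}\label{X}
G=f(x)+\sum_{j\in\ZZ/m}\bigl(y_{j,1}^4y_{j,2}+\cdots+y_{j,\ell-1}^4y_{j,\ell}
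+s_j\,y_{j,\ell}^5\bigr).
\end{equation}
For $\ell=1$ this is $f(x)+\sum_js_jy_j^5$, and the fibre over $s=0$ is a cone over $Q$.
Although some fibres are singular, $X$ itself is smooth.

\smallskip
\noindent{\sl Convention.} Let $\zeta=e^{2\pi\sqrt{-1}/m}$, and let $\TT$ be the torus
whose character group is the additive group $\ZZ[\zeta]$. Put
\[
\lambda_{j,k}=(-4)^{k-1}\zeta^j,\qquad \sigma_j=5\lambda_{j,\ell}.
\]
The torus scales $x_i$, $y_{j,k}$, $s_j$ with weights $0$, $-\lambda_{j,k}$, $\sigma_j$,
so $G$ is invariant. We evaluate equivariant parameters through the inclusion
$\ZZ[\zeta]\subset\CC$. No nonzero weight becomes zero, so every term of the localization
formula stays defined. We write $\alpha$ for a pair $(j,k)$, and set
\[
\kappa=\prod_\alpha(-\lambda_\alpha),\qquad
\Pi(x)=\prod_\alpha\Bigl(1-\frac{x}{\lambda_\alpha}\Bigr)=1+O(x^m),\qquad D=q\frac d{dq}.
\]

The fixed locus $\aleph=X^\TT$ consists of $Q$ and $N$ points $\pt_\alpha$. The state
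space is $\sH=H^*(\aleph,\CC)$, and $p\in\sH$ is the restriction of $c_1^\TT(\sO(1))$.
For $a_i\in\sH$ the correlators
\[
\langle a_1,\dots,a_n\rangle^X_{g,n}
=\sum_{d\ge0}(\kappa q)^d\int_{[\M_{g,n}(X,d)]^\vir}\prod_i\ev_i^*a_i\ \in\CC[\![q]\!]
\]
are defined by the virtual localization formula \cite{GP}. Descendant insertions are
defined in the same way, and unstable terms are always omitted.

We use two properties of these correlators. The first is a formula of Givental's type;
its notation is explained in Sections \ref{s1} and \ref{graphs}.

\begin{thm}\label{T1}
There are $\tau\in q\sH^{\rm ev}[\![q]\!]$ and $\Rl\in\End\sH[\![z,q]\!]$, with
$\Rl\equiv1$ mod $q$, such that the global and local $S$-matrices satisfy
$S(z)=S_\tau(z)\Rl(z)$. Put $R=\Delta\Rl$. Then for $2g-2+n>0$,
\[
\langle a_1,\dots,a_n\rangle^X_{g,n}=\langle a_1,\dots,a_n\rangle^{R.\omega}_{g,n}.
\]
\end{thm}

The second is a dimension count.

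\begin{thm}\label{T2}
For $2g-2+n>0$, the series $\langle p,\dots,p\rangle^X_{g,n}$ is a polynomial in $q$ of
degree at most $g-1+g/\ell$.
\end{thm}

Let $F_g(\sQ)=\sum_dN_{g,d}\sQ^d$ be the genus $g$ potential of $Q$. As usual, the degree
zero terms of $F_0$ and $F_1$ are $\frac56(\log\sQ)^3$ and $-\frac{25}{12}\log\sQ$. Write
\[
I^Q=\sum_{d\ge0}q^d\frac{\prod_{k=1}^{5d}(5H+kz)}{\prod_{k=1}^d(H+kz)^5}
=\sum_{i=0}^3I_i(q)\frac{H^i}{z^i},\qquad \sQ=q\,e^{I_1/I_0},
\]
\[
I_{1,1}=1+D\Bigl(\frac{I_1}{I_0}\Bigr),\qquad A_1=\frac{DI_{1,1}}{I_{1,1}},\qquad
B_k=\frac{D^kI_0}{I_0},\qquad Y=\frac1{1-5^5q},
\]
and let $\sR=\QQ[A_1,B_1,B_2,B_3,Y]\subset\QQ[\![q]\!]$. The main theorem, predicted in
\cite{YY} on the basis of \cite{BCOV} and proved in \cite{CGL}, is the following.

\begin{thm}[Yamaguchi--Yau polynomiality]\label{T3}
For $2g-2+n>0$,
\[
P_{g,n}:=\frac{Y^{g-1}I_{1,1}^n}{I_0^{2g-2}}\Bigl(\sQ\frac d{d\sQ}\Bigr)^nF_g\ \in\ \sR.
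\]
If $g\ge1$, then also $Y^{g-1}I_0^{2-2g}D^nF_g\in\sR$.
\end{thm}

The 2018 arXiv version of \cite{CGL} prints the second expression, while its proof works
with the first. In genus zero the first is the intended one. As in \cite{CGL}, convergence
follows at once.

\begin{thm}\label{T4}
For $g\ge2$, the series $F_g(\sQ)$ converges near $\sQ=0$.
\end{thm}

Theorems \ref{T1} and \ref{T2} express $P_{g,n}$, by induction on $g$, as a combination of
elements of $\sR$ whose coefficients are rational functions of $Y$. For $\ell=1$ these
functions have no finite pole except $Y=0$. For $\ell=g+1$ they have no pole at $Y=0$.
The two statements together give Theorem \ref{T3}.

\begin{remark}[Earlier proofs]
The proof in \cite{CGL} rests on the NMSP theory of \cite{CGLL}. That theory requires a new
moduli stack, a cosection localized cycle, a properness theorem and a vanishing theorem for
irregular graphs. A further induction over bipartite graphs then removes the
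Landau--Ginzburg vertices and yields a degree bound. Theorem \ref{T2}, whose proof is one
paragraph, replaces all of this. The proof of Guo, Janda and Ruan \cite{GJR} rests instead
on the localization formula of the logarithmic gauged linear sigma model. Recently Chang,
Guo, You and Zhang \cite{CGYZ} obtained finite generation in a larger ring, with
coefficients in $\QQ(q)$, from the original MSP theory, which they view as counting curves
on the cone over $Q$.
\end{remark}

\begin{remark}[Sources of the method]
Localizing on the smooth total space of a degenerating family, in particular for chain
polynomials, is an idea of Gu\'er\'e \cite{Gu}, who used it to compute Hodge integrals of
the general fibre. Fan and Lee \cite{FL} realized $Q$ as a fixed component for ordinary
stable maps, using the deformation to the normal cone; see also \cite{Wu}. The proof of
Theorem \ref{T1} follows Givental \cite{G2}, as adapted to non-isolated fixed loci in
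\cite{CGT,CGL}, and the integral in Section \ref{key} is also Givental's. From \cite{CGL}
we take the weights at roots of unity, the basis $\varphi_b$ and the induction on the genus.
For $\ell=1$ our fixed locus and $I$-function are those of the NMSP-$[0,1]$ theory. What is
new, as far as we know, is the use of the varieties \eqref{X} and the comparison of two
values of $\ell$. No result of \cite{CGL,CGLL,GJR,CGYZ} is used.
\end{remark}

Section \ref{s1} treats genus zero. Theorems \ref{T1} and \ref{T2} are proved in Sections
\ref{s2} and \ref{s3}. Section \ref{s4} deduces Theorems \ref{T3} and \ref{T4}, using a
property of $R$ at the isolated fixed points that is proved in Section \ref{key}. The
appendix records the classical genus zero facts about $Q$.

\section{The equivariant correlators and genus zero structures}\label{s1}

\subsection{The state space}

\begin{lemma}\label{smooth}
The variety $X$ is smooth of dimension $N+m+3$, and $c_1(X)$ is $N$ times the hyperplane
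class. Its fixed locus lies over $s=0$. It consists of $Q=X\cap(y=s=0)$ and the coordinate
points $\pt_\alpha$ of the $y_\alpha$. We have $p|_Q=H$ and $p|_{\pt_\alpha}=\lambda_\alpha$.
\end{lemma}

\begin{proof}
Suppose all partial derivatives of $G$ vanish at $(x,y,s)$. From $\partial G/\partial s_j=0$
we get $y_{j,\ell}=0$. If $k\ge2$ and $y_{j,k}=0$, then
$\partial G/\partial y_{j,k}=y_{j,k-1}^4$, so $y_{j,k-1}=0$. Hence $y=0$. Then $df(x)=0$
gives $x=0$, which is not a point of projective space. The other claims follow from
adjunction and from the fact that the $\lambda_\alpha$ are distinct and nonzero.
\end{proof}

The normal bundle of $Q$ has equivariant Chern roots $H-\lambda_\alpha$ and $\sigma_j$. Its
Euler class is the scalar $e_Q=\kappa\prod_j\sigma_j$, because $\Pi(H)=1$. The tangent
weights at $\pt_\alpha$ are
\begin{equation}\label{weights}
\lambda_\alpha\ (\text{five times}),\quad \lambda_\alpha-\lambda_\beta\ (\beta\ne\alpha),
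\quad\sigma_j\ (j\in\ZZ/m),\quad\text{with one copy of $5\lambda_\alpha$ removed}.
\end{equation}
Their product is
\[
e_\alpha=\delta(\lambda_\alpha),\qquad\text{where}\quad\delta(L):=\tfrac15e_Q\,L^4\,\Pi'(L).
\]

Give $\sH$ the pairing $(a,b)=\int_\aleph ab/e(N_{\aleph/X})$. Let $\phi_i,\phi^i$ be dual
bases and $\eta=\sum_i\phi_i\otimes\phi^i$; we suppress the usual signs for odd classes. We
have $\sH=\sH^{\rm ev}\oplus H^3(Q)$ and $\sH^{\rm ev}=\CC[p]/(p^4\Pi(p))$. On
$\sH^{\rm ev}$ the pairing is
\[
(a,b)=\frac5{e_Q}\sum_{x\in\CC}\Res_{p=x}\frac{ab\,dp}{p^4\Pi(p)}.
\]
So $(p^i,p^j)$ vanishes for $i+j<N+3$ and is nonzero for $i+j=N+3$. Inverting this
triangular matrix gives
\begin{equation}\label{eta}
\eta\in\operatorname{span}_\CC\{p^i\otimes p^j: i+j\le N+3\}\ \oplus\ H^3(Q)^{\otimes2}.
\end{equation}

\subsection{Correlators of the local theory}
The local theory is the GW theory of $\aleph$ twisted by
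$1/e(\mathbf R\pi_*\mathsf f^*N_{\aleph/X})$, where $\mathsf f$ is the universal map and
degree $d$ has weight $(\kappa q)^d$. For $\bt(z)\in q\sH^{\rm ev}[\![z,q]\!]$, let
$\la\cdots\ra^\bt_{g,n}$ be the sum over $k\ge0$ of $1/k!$ times the local correlator with
$k$ further insertions $\bt(-\psi)$. If $\bt=\tau$ does not depend on $z$, pushing forward
to $\M_{g,n}$ instead of integrating defines classes $\Omega^\tau_{g,n}(a_1,\dots,a_n)$.

\begin{lemma}\label{twist}
On $Q$, the local theory in genus $g$ is $e_Q^{g-1}$ times the ordinary GW theory, with
degree $d$ weighted by $q^d$.
\end{lemma}

\begin{proof}
The normal weights come in orbits under multiplication by $\zeta$, and
$\prod_j(x+\zeta^jc)=x^m-c^m$. Hence the twisting class is $e_Q^{g-1}\kappa^{-d}$ plus terms
of complex degree at least $m$. Both it and the virtual class are pulled back from the moduli
space with the fewest possible markings. That space has virtual dimension at most $3<m$.
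\end{proof}

At $\pt_\alpha$ the twisting class is $\prod_\chi e(\mathbb E^\vee\otimes\chi)/\chi$, where
$\chi$ runs over the tangent weights and $\mathbb E$ is the Hodge bundle. It is pulled back
under forgetful maps, so it equals $\Omega^\tau_{g,n}(1,\dots,1)$ for every $\tau$.

\subsection{The $S$-matrices}
Define
\[
S(z)a=a+\sum_i\phi^i\Bigl\langle a,\frac{\phi_i}{z-\psi}\Bigr\rangle^X_{0,2},\qquad
W(z,w)=\sum_{i,j}\phi^i\otimes\phi^j
\Bigl\langle\frac{\phi_i}{z-\psi},\frac{\phi_j}{w-\psi}\Bigr\rangle^X_{0,2}.
\]
Define $S_\tau$ and $W_\tau$ by the same formulas with $\la\cdots\ra^\tau_{0,2}$. (Our $S$
and $R$ are the adjoints of those in \cite{CGL}.) Each $q$-coefficient of $S$ is rational in
$z$, and we expand it at $z=0$ unless we say otherwise. Each $q$-coefficient of $S_\tau$ is
a polynomial in $z^{-1}$. The matrix $S_\tau$ is block diagonal for the components of
$\aleph$, and at $\pt_\alpha$ it is $e^{\tau_\alpha/z}$, where $\tau_\alpha=\tau|_{\pt_\alpha}$.
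The string equation gives
\[
zS(z)\one=z+\sum_i\phi^i\Bigl\langle\frac{\phi_i}{z-\psi}\Bigr\rangle^X_{0,1},\qquad
S_\tau(z)\one=\one+\frac\tau z+O(z^{-2}).
\]
Let $[\,\cdot\,]_+$ denote the part with nonnegative powers of $z$, and put
\[
\bar a(z)=[S_\tau(z)^{-1}a(z)]_+,\qquad\theta=zD+p .
\]
We use four standard facts; see \cite{G2,G3} and \cite[Appendix 2]{CG}.

\begin{enumerate}
\item[(S1)] $(z+w)W=(S(z)\otimes S(w))\eta-\eta$. In particular $S(-z)^*=S(z)^{-1}$. The
same holds for $W_\tau$ and $S_\tau$.
\item[(S2)] $\theta\circ S=S\circ(zD+p\,*)$ and $\theta\circ S_\tau=S_\tau\circ\nabla$, where
$\nabla=zD+(p+D\tau)*_\tau$. Here $*$ and $*_\tau$ are the global and local quantum products.
\item[(S3)] (Dijkgraaf--Witten \cite{DW}.) If $\tau=\sum_i\phi^i\la\one,\phi_i\ra^\bt_{0,2}$,
then $\la\cdots\ra^\bt_{0,2}=\la\cdots\ra^\tau_{0,2}$ for all descendant insertions.
\item[(S4)] (Kontsevich--Manin \cite{KM}.) For $2g-2+n>0$,
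\[
\la a_1(-\psi),\dots,a_n(-\psi)\ra^\tau_{g,n}
=\int_{\M_{g,n}}\Omega^\tau_{g,n}\bigl(\bar a_1(-\psi_1),\dots,\bar a_n(-\psi_n)\bigr).
\]
\end{enumerate}

Let $a\in\sH[\![z,q]\!]$. Divide (S1) for $W_\tau$ by $z+w$, expanding in powers of $z/w$.
Pair the second factor with $a(-w)$ and take the coefficient of $w^{-1}$. The result is
\begin{equation}\label{bar}
a(z)+\sum_i\phi^i\lla a(-\psi),\frac{\phi_i}{z-\psi}\rra^\tau_{0,2}=S_\tau(z)\,\bar a(z).
\end{equation}

\subsection{The mirror formula}
The bundle $\sO(5)$ is convex. So by \cite{KKP} the genus zero invariants of $X$ with
insertions $p^i$ are the $e(\sO(5))$-twisted invariants of $\PP^{N+4}$, divided by
$\prod_j\sigma_j$. Givental's equivariant mirror theorem for index at least two
\cite[\S9]{G1} therefore reads
\begin{equation}\label{mirror}
S(z)\one=I^X:=\sum_{d\ge0}q^d
\frac{\prod_{k=1}^{5d}(5p+kz)}{\prod_{k=1}^d(p+kz)^5\,\Pi(p+kz)}.
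\end{equation}
(The coefficients in his formula are polynomial in the weights, so five of the weights may
be set to zero.) The next two lemmas give the rest of $S$.

\begin{lemma}\label{columns}
For $0\le j\le N+3$ there is $\beta_j\in\CC[p,z]$ of degree at most $j-N$, hence zero for
$j<N$, such that $S(z)p^j=\bigl(\theta^j-q\beta_j(\theta,z)\bigr)S(z)\one$.
\end{lemma}

\begin{proof}
In this proof we expand at $z=\infty$. The coefficient of $q^d$ in $\theta^jI^X$ is a sum of
monomials $p^az^b$ with $a\ge0$ and $a+b\le j-Nd$. Since $j<2N$, we get
$[\theta^jI^X]_+=p^j+q\beta_j(p,z)$ with $\deg\beta_j\le j-N$. Since $\deg\beta_j<N$, the same
formula gives $[\beta_j(\theta,z)I^X]_+=\beta_j(p,z)$. Hence
$(\theta^j-q\beta_j(\theta,z))I^X=p^j+O(z^{-1})$. By (S2) the left side is $S(z)v(z)$ with
$v\in\sH[z][\![q]\!]$. As $S(z)=1+O(z^{-1})$, this forces $v=p^j$.
\end{proof}

\begin{lemma}\label{odd}
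For $a\in H^3(Q)$ we have $S(z)a=a$.
\end{lemma}

\begin{proof}
The shift $j\mapsto j+m/2$ is an automorphism of $X$. It is the identity on $Q$ and inverts
$\TT$. So for $b\in H^3(Q)$, the degree $d$ part of $\langle a,b\rangle^X_{0,2}$ is an even
function of the equivariant parameters. It is also homogeneous of degree $3-(N+m+Nd+2)$,
which is odd. Hence it vanishes, and the divisor equation gives $p*a=H\cup a=0$. By (S2),
$\theta S(z)a=0$. By parity $S(z)a$ takes values in $H^3(Q)$, where $\theta=zD$. So $S(z)a$
does not depend on $q$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{s2}

\subsection{Graph sums}\label{graphs}
Let $U\in\End\sH[\![z,q]\!]$ satisfy $U(-z)^*U(z)=1$ and $U\equiv1$ mod $(z,q)$. Put
\[
T_U(z)=z\bigl(U(z)\one-\one\bigr),\qquad
V_U(z,w)=\frac{(U(z)\otimes U(w))\eta-\eta}{z+w}.
\]

\begin{definition}
Given classes $\Omega_{g,n}$, define $\langle a_1,\dots,a_n\rangle^{U.\Omega}_{g,n}$ as a sum
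over the stable graphs $\Gamma$ of genus $g$ with $n$ legs, weighted by $1/|\Aut\Gamma|$. The
$i$-th leg carries $U(z)a_i$, and each edge carries $V_U$. A vertex of genus $g_v$ and valence
$n_v$ carries
\[
\sum_{k\ge0}\frac1{k!}\int_{\M_{g_v,n_v+k}}\Omega_{g_v,n_v+k}(\,\cdots,T_U,\dots,T_U),
\]
with $k$ extra insertions $T_U$. At every marking the variable $z$ or $w$ is replaced by
$-\psi$.
\end{definition}

This is the integrated form of the $R$-matrix action \cite{G2,PPZ}. The sum converges
$q$-adically because $T_U=O(qz)+O(z^2)$.

Let $\omega$ equal $\Omega^\tau$ on $Q$, and let $\omega_{g,n}(1,\dots,1)=e_\alpha^{g-1}$ at
$\pt_\alpha$. Let $\Delta(z)$ be the identity on $H^*(Q)$, and at $\pt_\alpha$ let it be the
scalar
\begin{equation}\label{Delta}
\Delta_\alpha(z)=\exp\Bigl(-\sum_\chi\gamma(z/\chi)\Bigr),\qquad
\gamma(x)=\sum_{k\ge1}\frac{\mathsf B_{2k}\,x^{2k-1}}{2k(2k-1)}.
\end{equation}
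Here $\chi$ runs over the weights \eqref{weights} and $\mathsf B_{2k}$ are the Bernoulli
numbers. Mumford's formula for the Chern character of $\mathbb E$ (\cite{Mu}; see
\cite{FP,G2} for this form) says that for $a_i\in\sH[\![z,q]\!]$,
\begin{equation}\label{Mumford}
\int_{\M_{g,n}}\Omega^\tau_{g,n}\bigl(a_1(-\psi_1),\dots,a_n(-\psi_n)\bigr)
=\langle a_1,\dots,a_n\rangle^{\Delta.\omega}_{g,n}.
\end{equation}

\subsection{Cutting a fixed curve}
Let $C\to X$ be a $\TT$-fixed stable map. Call a component of $C$ \emph{moving} if it does not
map into $\aleph$. A finite cover of $\TT$ acts nontrivially on such a component. So it is
rational and has at most two special points, each with nonzero tangent weight. On the other
components the action is trivial.

A node joining a moving and a non-moving component has nonzero smoothing weight, so it
persists in the fixed locus. Cut $C$ at some nodes of this kind. Up to symmetries of the
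gluing pattern, the corresponding open and closed part of the fixed locus is the fibre
product, over copies of $\aleph$, of the corresponding loci for the pieces. Apply the
normalization sequence at these nodes to the obstruction theory, as in \cite[\S4]{GP}. Its
fixed part shows that the virtual class is the diagonal pullback of the product of the
virtual classes of the pieces. Its moving part, with the smoothing line, gives a factor
$e(N_{\aleph/X})/(-\psi-\psi')$ for each node. Thus localization contributions multiply, and
each cut node inserts
\begin{equation}\label{node}
\frac{\eta}{-\psi-\psi'}.
\end{equation}
A piece with no moving component contributes a local correlator. We never need to compute the
other pieces, so families of orbits and nodes of weight zero inside them do no harm.

Let $\langle\cdots\rangle'$ be the part of the localization sum in which every marking that
carries a denominator lies on a moving component. There $\psi$ is invertible, so the following
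are power series in $z$ and $w$:
\[
\bt(z)=\sum_i\phi^i\Bigl\langle\frac{\phi_i}{z-\psi}\Bigr\rangle'_{0,1},\qquad
\Lambda_a(z)=a+\sum_i\phi^i\Bigl\langle a,\frac{\phi_i}{z-\psi}\Bigr\rangle'_{0,2},
\]
\[
E(z,w)=\sum_{i,j}\phi^i\otimes\phi^j
\Bigl\langle\frac{\phi_i}{z-\psi},\frac{\phi_j}{w-\psi}\Bigr\rangle'_{0,2}.
\]
The series $\bt$, $\Lambda_a-a$ and $E$ are divisible by $q$, and $\bt$ is an even class.

\subsection{Stable graphs in descendants}
Let $2g-2+n>0$. The map from the pointed curve $C$ to its stable model contracts every moving
component. Take the union of the non-moving components, and call one of its connected
components a \emph{vertex} if it is not contracted to a point.

Each connected component of the closure of the complement of the vertices lies in a fibre of
the contraction. It is therefore a tree of rational curves of one of three kinds:
\begin{itemize}
\item a \emph{tail}, attached to a vertex at one node and carrying no marking;
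\item a \emph{leg}, attached at one node and carrying one marking;
\item an \emph{edge}, attached at two nodes and carrying no marking.
\end{itemize}
It meets the vertices along moving components. The vertices, edges and markings form a stable
graph. Conversely, gluing such pieces along a stable graph gives a fixed map with exactly
these vertices. By \eqref{node},
\begin{equation}\label{desc}
\langle a_1,\dots,a_n\rangle^X_{g,n}
=\sum_\Gamma\frac1{|\Aut\Gamma|}\prod_v\la\cdots\ra^\bt_{g_v,n_v},
\end{equation}
with $\Lambda_{a_i}(-\psi)$ on the legs and $E(-\psi,-\psi')$ on the edges. The term $a_i$ of
$\Lambda_{a_i}$ accounts for a marking that lies on a vertex.

\subsection{Tails, legs and edges}
Define $\tau$ from $\bt$ by (S3). We compute $S$ and $W$ by the same cutting. If a marking
with a denominator is not on a moving component, we cut out the maximal connected non-moving
subcurve containing it.

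For $S(z)a$ this subcurve carries tails, and either the first marking or a leg ending in it.
By (S3) and \eqref{bar},
\[
S(z)a=\Lambda_a(z)+\sum_i\phi^i\lla\Lambda_a(-\psi),\frac{\phi_i}{z-\psi}\rra^\bt_{0,2}
=S_\tau(z)\overline{\Lambda_a}(z).
\]
So $\Rl(z)a:=\overline{\Lambda_a}(z)$ gives the factorization $S=S_\tau\Rl$.

For $W$, the terms with both markings on one non-moving subcurve sum to $W_\tau$. Every other
term consists of an edge, each end of which is either a marking or is attached to a
non-moving subcurve containing a marking. Applying \eqref{bar} in each variable gives
\[
W=W_\tau+\bigl(S_\tau(z)\otimes S_\tau(w)\bigr)\bar E,
\]
where the bar acts in both variables. By (S1), $\bar E=V_{\Rl}$.

Finally, $\psi$ is nilpotent on a non-moving component, so $[zS(z)\one]_+=z+\bt(z)$. Hence
\[
z\Rl(z)\one=\bigl[S_\tau^{-1}(z+\bt)\bigr]_+=z-\tau+\bar\bt,\qquad\text{that is,}\qquad
\overline{\bt-\tau}=T_{\Rl}.
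\]

\subsection{Stable graphs in ancestors}
At each vertex of \eqref{desc} write $\bt=\tau+(\bt-\tau)$, expand in $\bt-\tau$, and apply
(S4). By the three identities just proved,
\[
\langle a_1,\dots,a_n\rangle^X_{g,n}=\langle a_1,\dots,a_n\rangle^{\Rl.\Omega^\tau}_{g,n}.
\]
Now substitute \eqref{Mumford} at each vertex. This gives a graph sum for $\omega$ with
$\Delta\Rl a_i=Ra_i$ on the legs, two kinds of edges and two kinds of extra insertions. The
two kinds add up to
\[
V_\Delta+(\Delta(z)\otimes\Delta(w))V_{\Rl}=V_R,\qquad T_\Delta+\Delta T_{\Rl}=T_R .
\]
A vertex that is unstable without its extra insertions contributes zero by dimension, since
each of them is divisible by $\psi$. So the sum is
$\langle a_1,\dots,a_n\rangle^{R.\omega}_{g,n}$. \qed

\section{Proof of Theorem \ref{T2}}\label{s3}

A connected projective curve in $X$ lies in one fibre over $\bA^m$. So $\M_{g,n}(X,d)$ is a
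closed substack of $\M_{g,n}(\PP^{N+4},d)\times\bA^m$, and it is proper over $\bA^m$. By Lemma
\ref{smooth} its virtual dimension is $k+n$, where $k=(N+m)(1-g)+Nd$. Push the class
$\prod_i\ev_i^*c_1^\TT(\sO(1))\cap[\M_{g,n}(X,d)]^\vir$ forward to the equivariant Chow group
$A^\TT_k(\bA^m)$. By localization, the result is our integral times the class
$[0]=\prod_j\sigma_j\cdot[\bA^m]$ of the origin. The group $A_k^\TT(\bA^m)$ is zero for $k>m$.
Hence the integral vanishes unless $Nd\le N(g-1)+mg$, that is, unless $d\le g-1+g/\ell$. \qed

\section{Proof of Theorems \ref{T3} and \ref{T4}}\label{s4}

The matrix $\Delta$ commutes with $\nabla$, and $R=\Delta S_\tau^{-1}S$. So (S2) and Lemma
\ref{columns} give
\begin{equation}\label{Rcol}
R(z)p^j=\bigl(\nabla^j-q\beta_j(\nabla,z)\bigr)R(z)\one,\qquad0\le j\le N+3.
\end{equation}
We write $R=\sum_kR_kz^k$ and $\sR_\CC=\CC[A_1,B_1,B_2,B_3,Y]$.

\subsection{The $R$-matrix at the quintic}
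Put
\[
\varphi_0=I_0,\qquad\varphi_1=I_0I_{1,1}H,\qquad\varphi_2=\frac{Y}{I_0I_{1,1}}H^2,\qquad
\varphi_3=\frac Y{I_0}H^3,
\]
and let $\mathcal L$ be their $\sR_\CC$-span.

\begin{lemma}\label{RQ}
We have $\tau|_Q=(I_1/I_0)H$, and $R$ is the identity on $H^3(Q)$. Modulo $z^{m-3}$,
\[
R\one|_Q\equiv\varphi_0,\qquad Rp|_Q\equiv\varphi_1+zB_1\varphi_0 .
\]
For $k<m-3$, the class $R_kp^j|_Q$ lies in $\mathcal L$ if $j<N$, and in
$\mathcal L+q\mathcal L$ if $N\le j\le N+3$.
\end{lemma}

\begin{proof}
Work on $Q$ and put $\tau'=(I_1/I_0)H$. Give $H$ and $z$ degree one. Since $c_1(Q)=0$, the
matrix $S_{\tau'}$ preserves degree. Since $\Pi(x)=1+O(x^m)$, the series $I^X|_Q$ and $I^Q$
differ by terms of degree at least $m$. As $H^4=0$, Lemma \ref{twist} and \eqref{Qmirror} give
\[
S_{\tau'}^{-1}I^X|_Q=I_0+O(z^{m-3}).
\]
This has no negative powers of $z$, and neither does $S_\tau^{-1}I^X|_Q=R\one|_Q$. Suppose
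$\tau|_Q\equiv\tau'$ mod $q^d$, which holds for $d=1$. Then the difference of the two series
is $\pm(\tau|_Q-\tau')/z$ modulo $q^{d+1}$, so $\tau|_Q\equiv\tau'$ mod $q^{d+1}$. Hence
$\tau|_Q=\tau'$ and $R\one|_Q\equiv\varphi_0$.

For degree reasons $S_\tau$ is the identity on $H^3(Q)$. By Lemma \ref{odd}, so is $R$.

On $Q$ we now have $\nabla=zD+I_{1,1}H*_\tau$. By \eqref{Qproduct}, with $\varphi_4=0$,
\[
\nabla\varphi_b=\varphi_{b+1}+zC_b\varphi_b,\qquad
(C_0,C_1,C_2,C_3)=(B_1,\ A_1+B_1,\ Y-1-A_1-B_1,\ Y-1-B_1).
\]
Since $D\sR\subset\sR$, the operator $\nabla$ preserves $\mathcal L[z]$. The remaining claims
follow from \eqref{Rcol}.
\end{proof}

By the divisor equation, $\omega_{h,k}=e_Q^{h-1}\Omega^Q_{h,k}$ on $Q$, where $\Omega^Q_{h,k}$
is the ordinary GW class with Novikov variable $\sQ=qe^{I_1/I_0}$.

\begin{lemma}\label{vertex}
Let $2h-2+k>0$. The class
\[
\Theta=Y^{h-1}I_0^{-(2h-2+k)}\,\Omega^Q_{h,k}(\varphi_{b_1},\dots,\varphi_{b_k})
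\]
is a class in $H^*(\M_{h,k},\QQ)$ multiplied by $1$ or by some $P_{h,k'}$ with $2h-2+k'>0$.
\end{lemma}

\begin{proof}
If some $b_i=0$ and $(h,k-1)$ is stable, the fundamental class axiom shows that $\Theta$ is
pulled back from the corresponding class on $\M_{h,k-1}$. This reduces us to three cases.

Suppose all $b_i\ge1$. The virtual dimension is $k$, so $\Theta=0$ unless all $b_i=1$. In that
case $\Theta$ has top degree, and its integral is $P_{h,k}$ by the divisor equation.

Suppose $(h,k)=(0,3)$ and $b_3=0$. Then $\Theta=Y^{-1}\int_Q\varphi_{b_1}\varphi_{b_2}$, which
is $5$ or $0$.

Suppose $(h,k)=(1,1)$ and $b_1=0$. Then $\Theta=\Omega^Q_{1,1}(1)\in H^0(\M_{1,1})$. By the
gluing axiom it is the Euler characteristic $-200$.
\end{proof}

\subsection{The $R$-matrix at the points}
At $\pt_\alpha$ we have $\nabla=zD+L_\alpha$, where $L_\alpha=\lambda_\alpha+D\tau_\alpha$. Put
\[
h_\alpha=\bigl(e_\alpha/\delta(L_\alpha)\bigr)^{1/2}\in1+q\CC[\![q]\!],\qquad
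\KK=\CC\bigl[L,(L\Pi'(L))^{-1}\bigr].
\]
Let $\KK_j\subset\KK$ consist of the functions that are $O(L^j)$ as $L\to\infty$. The following
is proved in Section \ref{key}.

\begin{proposition}\label{keyprop}
The $L_\alpha$ are the $N$ roots of $\Pi(L)=5^5q$. There is a series $r\in1+z\KK_0[\![z]\!]$,
the same for all $\alpha$, such that $R(z)\one|_{\pt_\alpha}=h_\alpha\,r(L_\alpha,z)$.
\end{proposition}

We may thus regard $q=\Pi(L)/5^5$ as an element of $\KK_N$, and $D$ as the derivation
$(\Pi/\Pi')\,d/dL$. This derivation preserves each $\KK_j$, and $D\delta/\delta\in\KK_0$. The
operator $h_\alpha^{-1}\nabla h_\alpha=L+zD-\frac z2D\delta/\delta$ therefore maps
$\KK_j[\![z]\!]$ to $\KK_{j+1}[\![z]\!]$. By \eqref{Rcol}, for $j\le N+3$,
\begin{equation}\label{Rpt}
R_kp^j|_{\pt_\alpha}=h_\alpha\,r_{j,k}(L_\alpha),\qquad
r_{j,k}\in\KK_j\ \text{independent of }\alpha .
\end{equation}

\subsection{Proof of Theorem \ref{T3}}
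Since $D=I_{1,1}\,\sQ\,d/d\sQ$, we have
\[
P_{g,n+1}=\bigl(D+(g-1)(2B_1+1-Y)-nA_1\bigr)P_{g,n}.
\]
The series $Y^{g-1}I_0^{2-2g}D^nF_g$ satisfy the same recursion without the term $nA_1$, and
they equal $P_{g,n}$ for $n\le1$. Also $P_{0,3}=5$ by \eqref{Qmirror}. As $D\sR\subset\sR$, it
remains to treat $P_{1,1}$, and $P_{g,0}$ for $g\ge2$.

Fix $g\ge1$ and assume the theorem in all lower genera. Put $n=1$ if $g=1$, and $n=0$
otherwise. Take $m=6g$, and let $\ell$ be $1$ or $g+1$. Define subrings of $\CC(q)=\CC(Y)$ by
\[
\sA_1=\CC[Y,Y^{-1}],\qquad\sA_{g+1}=\{u\in\CC(Y):u\text{ is regular at }Y=0\}.
\]
The point $Y=0$ is $q=\infty$. We claim that for both values of $\ell$,
\begin{equation}\label{claim}
P_{g,n}\in\sR_\CC\cdot\sA_\ell,
\end{equation}
where the right side consists of finite sums of products.

By Theorem \ref{T2}, $Y^{g-1}\langle p,\dots,p\rangle^X_{g,n}\in\sA_\ell$. Indeed $q\in\sA_1$,
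and for $\ell=g+1$ the correlator has degree at most $g-1$. We expand this series by Theorem
\ref{T1}, assigning each vertex to a component of $\aleph$. If $\Gamma$ has $\epsilon$ edges,
we distribute the prefactor as $Y^{g-1}=Y^\epsilon\prod_vY^{g_v-1}$.

\smallskip\noindent{\sl Step 1: the dilaton shift.}
At a vertex, $R_0\one$ is a scalar $h$, equal to $I_0$ or $h_\alpha$. Write
$T_R=(h-1)z+\tilde T$, where $\tilde T=\sum_{k\ge1}z^{k+1}R_k\one$. By the dilaton equation and
the binomial series, summing over the insertions $(1-h)\psi$ multiplies a vertex with $n'$
other insertions by $h^{-(2g_v-2+n')}$. Here $n'$ includes the insertions of $\tilde T$. Since
$\tilde T=O(z^2)$, the remaining sum is finite.

\smallskip\noindent{\sl Step 2: the insertions.}
By \eqref{eta} and Lemma \ref{RQ}, the coefficient of $z^aw^b$ in $V_R$ is a $\CC$-linear
combination of tensors
\[
R_kp^i\otimes R_{k'}p^j,\qquad k+k'=a+b+1,\quad i+j\le N+3 .
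\]
We have $\sum_v(3g_v-3+n_v)=3g-3+n-\epsilon$. So by dimension, only the $R_k$ with
$k\le3g-3+n<m-3$ occur, whether on edges, on legs or in $\tilde T$. Thus Lemma \ref{RQ}
applies to every insertion at a quintic vertex, and we may take $\tilde T=0$ there.

\smallskip\noindent{\sl Step 3: the leading graph.}
The graph with one quintic vertex and no edge contributes $e_Q^{g-1}P_{g,0}$ if $g\ge2$. If
$g=1$, its leg carries $\varphi_1-\psi B_1\varphi_0$, and it contributes
$P_{1,1}+\frac{200}{24}B_1$.

\smallskip\noindent{\sl Step 4: the other graphs.}
In every other graph each quintic vertex has genus less than $g$, by stability and because
$n\le1$. Apart from the powers of $q$ allowed in Lemma \ref{RQ}, such a vertex contributes an
element of $\sR_\CC$, by Lemma \ref{vertex} and induction.

At a point vertex, each insertion carries one factor $h_\alpha$, by \eqref{Rpt}. Together with
Step 1 these factors turn $(Ye_\alpha)^{g_v-1}$ into
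$(Ye_\alpha h_\alpha^{-2})^{g_v-1}=(Y\delta(L_\alpha))^{g_v-1}$. The integrals of
$\psi$-classes are rational numbers.

Fix $\Gamma$ and the set $V'$ of its point vertices, and sum over their labels $\alpha$. The
result is a finite $\sR_\CC$-linear combination of terms
\begin{equation}\label{term}
u=Y^\epsilon q^c\prod_{v\in V'}\ \sum_\alpha\bigl(Y\delta(L_\alpha)\bigr)^{g_v-1}u_v(L_\alpha),
\end{equation}
where
\[
c\ge0,\qquad u_v\in\KK_{j_v},\qquad Nc+\sum_{v\in V'}j_v\le(N+3)\epsilon+n .
\]
The last inequality holds because an insertion $R_kp^j$ adds at most $j$ to its left side, at
either kind of vertex. Each sum over $\alpha$ is symmetric in the roots of $\Pi(L)=5^5q$, so
$u\in\CC(q)$. We check that $u\in\sA_\ell$.

If $\ell=1$, then $\Pi(L)=1-L^m$. So $\KK=\CC[L,L^{-1}]$, the function $\delta$ is a monomial,
and the $L_\alpha$ are the $m$-th roots of $Y^{-1}$. Hence $u\in\CC[Y,Y^{-1}]$.

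If $\ell=g+1$, let $q\to\infty$. Then $|L_\alpha|\asymp|q|^{1/N}$, $|Y|\asymp|q|^{-1}$ and
$|Y\delta(L_\alpha)|\asymp|q|^{3/N}$. So $u=O(|q|^{\nu/N})$, where
\[
\nu=3\epsilon+n+3\sum_{v\in V'}(g_v-1)\le3(3g-3+n)+n+3(g-1)<12g\le N .
\]
A rational function that is $o(|q|)$ is regular at $q=\infty$. Hence $u\in\sA_{g+1}$. This
proves \eqref{claim}.

\smallskip\noindent{\sl Step 5: conclusion.}
Consider the ideal $\{u\in\CC[Y]:uP_{g,n}\in\sR_\CC\}$. By \eqref{claim} for $\ell=1$, it
contains a power of $Y$. By \eqref{claim} for $\ell=g+1$, it contains a polynomial with nonzero
constant term. So it is the unit ideal, and $P_{g,n}$ is a polynomial in the five generators
with complex coefficients. The generators and $P_{g,n}$ have rational $q$-expansions. Applying
a $\QQ$-linear projection $\CC\to\QQ$ to the coefficients gives $P_{g,n}\in\sR$. \qed

\begin{remark}
Here is a check, which is not used above and whose computation we omit. For $g=\ell=1$ the
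leading graph gives $P_{1,1}+\frac{25}3B_1$. The loop at a quintic vertex gives
$\frac12A_1+2B_1-\frac15(Y-1)$. The graphs at the points give $\frac7{60}(Y-1)$ plus a
constant. The total is constant exactly when
$P_{1,1}=-\frac12A_1-\frac{31}3B_1+\frac1{12}Y-\frac{13}6$, which is Zinger's formula \cite{Zi}.
\end{remark}

\subsection{Proof of Theorem \ref{T4}}
The series $I_0$ and $I_1$ converge for $|q|<5^{-5}$, and $I_0(0)=I_{1,1}(0)=1$. So the five
generators are holomorphic near $q=0$, and so is $F_g=I_0^{2g-2}Y^{1-g}P_{g,0}$. The map
$q\mapsto\sQ$ is biholomorphic near $0$. \qed

\section{Proof of a key property}\label{key}

We prove Proposition \ref{keyprop}. We show that $R\one|_{\pt_\alpha}$ is the only solution of
a differential equation with a given initial value, and then write down a solution.

\subsection{The Picard--Fuchs equation}
Put $\mathcal P(\theta)=\theta^5\Pi(\theta)-q\prod_{k=1}^5(5\theta+kz)$. By \eqref{mirror},
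$\mathcal P(\theta)I^X=0$. So $\rho=R\one|_{\pt_\alpha}\in\CC[\![z,q]\!]$ satisfies
\begin{equation}\label{PF}
\mathcal P(zD+L_\alpha)\rho=0,\qquad\rho|_{q=0}=\Delta_\alpha(z).
\end{equation}
Setting $z=0$ gives $\Pi(L_\alpha)=5^5q$, because $\rho$ and $L_\alpha$ are units. The
$L_\alpha$ are distinct, so they are all the roots.

The solution of \eqref{PF} is unique. Indeed, the coefficient of $q^d$ in the equation involves
the coefficients of $\rho$ up to order $d$. The last of these is multiplied by
$(\lambda_\alpha+dz)^5\Pi(\lambda_\alpha+dz)$, which is nonzero for $d\ge1$.

\subsection{A solution by stationary phase}
Let $\lambda_1,\dots,\lambda_{N+5}$ be the $\lambda_\alpha$ together with five zeros, so that
$\prod_i(x-\lambda_i)=\kappa x^5\Pi(x)$. Consider the function
\[
\mathcal W=\sum_i(e^{u_i}+\lambda_iu_i)-e^v\qquad\text{on the hyperplane}\qquad
\sum_iu_i-5v=\log(\kappa q).
\]
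Let $L$ be generic and $q=\Pi(L)/5^5$. There is a critical point with $e^{u_i}=L-\lambda_i$ and
$e^v=5L$. The Lagrange multiplier is $L$, so the critical value $\mathcal W_c$ satisfies
$D\mathcal W_c=L$. Let $\Phi_k$ be the formal stationary phase expansion of
$\int e^{\mathcal W/z+kv}$ at this point, for a translation invariant measure.

Use the constraint to eliminate $u_i$. Then $zD-\lambda_i$ multiplies the integrand by
$e^{u_i}$, provided the amplitude does not involve $u_i$. Doing this for each $i$ in turn gives
$\prod_i(zD-\lambda_i)\Phi_1=\kappa q\,\Phi_6$. Eliminating $v$ instead gives
$(5zD+kz)\Phi_k=\Phi_{k+1}$. Hence $\mathcal P(zD)\Phi_1=0$.

Let $\xi_i$ and $\xi_0$ be the displacements of $u_i$ and $v$ from the critical point, and put
$\varepsilon(\xi)=e^\xi-1-\xi$. Then
\begin{equation}\label{phase}
\mathcal W-\mathcal W_c=\sum_{i\ge1}(L-\lambda_i)\,\varepsilon(\xi_i)-5L\,\varepsilon(\xi_0),
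\qquad\sum_{i\ge1}\xi_i=5\xi_0 .
\end{equation}
In the coordinates $\xi_1,\dots,\xi_{N+5}$ the Hessian has entries
$(L-\lambda_i)\delta_{ij}-L/5$. Its determinant is
\[
\prod_i(L-\lambda_i)\Bigl(1-\frac L5\sum_i\frac1{L-\lambda_i}\Bigr)
=-\frac\kappa5L^6\,\Pi'(L).
\]
This has degree $N+5$, the size of the matrix, so the inverse Hessian has entries in
$\KK_{-1}$. The Taylor coefficients of \eqref{phase} lie in $\KK_1$, and the amplitude is
$e^v=5Le^{\xi_0}$. By Wick's formula, up to a factor independent of $L$,
\[
\Phi_1=e^{\mathcal W_c/z}\,\delta(L)^{-1/2}\,r(L,z),\qquad r=1+\sum_{k\ge1}r_k(L)z^k .
\]
Each term of $r_k$ is a product of some number $a$ of Taylor coefficients of \eqref{phase} and
$a+k$ entries of the inverse Hessian. So $r_k\in\KK_{-k}\subset\KK_0$.

It follows that $\mathcal P(zD+L)$ annihilates $\delta^{-1/2}r$. After multiplication by
$\delta^{1/2}$ this is an identity in $\KK[\![z]\!]$, so we may substitute $L=L_\alpha$. Thus
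$h_\alpha r(L_\alpha,z)$ solves the differential equation in \eqref{PF}.

\subsection{The initial value}
At $q=0$ we have $h_\alpha=1$ and $L_\alpha=\lambda_\alpha$. For this value of $L$ the Hessian
is still nondegenerate, and $\xi_\alpha$ drops out of \eqref{phase}. Use the constraint to
eliminate $\xi_\alpha$. The expansion then factors into one-variable expansions, which are given
by Stirling's series:
\[
\int_{\mathbb R}e^{-a\varepsilon(\xi)}d\xi=\int_{\mathbb R}e^{-a\varepsilon(\xi)}e^\xi d\xi
=e^aa^{-a}\Gamma(a)\sim(2\pi/a)^{1/2}e^{\gamma(1/a)} .
\]
Here $a=-(\lambda_\alpha-\lambda_i)/z$ for $\xi_i$, and $a=5\lambda_\alpha/z$ for $\xi_0$. As
$\gamma$ is odd,
\[
r(\lambda_\alpha,z)=\exp\Bigl(\gamma\Bigl(\frac z{5\lambda_\alpha}\Bigr)
-\sum_{i\ne\alpha}\gamma\Bigl(\frac z{\lambda_\alpha-\lambda_i}\Bigr)\Bigr).
\]
Also $\sum_j\gamma(z/\sigma_j)=0$, because $\sigma_{j+m/2}=-\sigma_j$. By \eqref{weights} and
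\eqref{Delta}, we get $r(\lambda_\alpha,z)=\Delta_\alpha(z)$. By uniqueness,
$\rho=h_\alpha r(L_\alpha,z)$. \qed

\appendix
\section{Genus zero theory of the quintic}

Let $\tau=(I_1/I_0)H$. The mirror theorem for $Q$ and the resulting formula for the Yukawa
coupling \cite{G1} state that
\begin{equation}\label{Qmirror}
I^Q=I_0\,S_\tau(z)\one,\qquad
\Bigl(\sQ\frac d{d\sQ}\Bigr)^3F_0=\frac{5Y}{I_0^2I_{1,1}^3}.
\end{equation}
Together with the grading, this gives
\begin{equation}\label{Qproduct}
H*_\tau1=H,\qquad H*_\tau H=\frac{Y}{I_0^2I_{1,1}^3}H^2,\qquad H*_\tau H^2=H^3,\qquad
H*_\tau H^3=0 .
\end{equation}
The ring $\sR$ is closed under $D$. This follows from $DY=Y^2-Y$, from
$DB_k=B_{k+1}-B_1B_k$, and from the two relations of \cite{YY} (see also \cite{ZZ})
\begin{align*}
B_4&=(Y-1)\bigl(2B_3+\tfrac75B_2+\tfrac25B_1+\tfrac{24}{625}\bigr),\\
DA_1&=(Y-1)\bigl(A_1+2B_1+\tfrac25\bigr)-A_1^2-2A_1B_1+2B_1^2-4B_2 .
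\end{align*}
The first is the Picard--Fuchs equation for $I_0$. The second is the coefficient of $D^2$ in the
factorization $(D-C_3)(D-C_2)(D-C_1)(D-C_0)$ of the monic Picard--Fuchs operator.

\begin{thebibliography}{CGYZ}

\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri and C. Vafa,
\emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes},
Comm. Math. Phys. 165 (1994).

\bibitem[CGL]{CGL} H.-L. Chang, S. Guo and J. Li, \emph{Polynomial structure of Gromov--Witten
potential of quintic $3$-folds}, Ann. of Math. 194 (2021), 585--645.

\bibitem[CGLL]{CGLL} H.-L. Chang, S. Guo, J. Li and W.-P. Li, \emph{The theory of
$N$-mixed-spin-$P$ fields}, Geom. Topol. 25 (2021).

\bibitem[CGYZ]{CGYZ} H.-L. Chang, S. Guo, L. You and H. Zhang, \emph{Conifold gap for the
quintic threefold}, arXiv:2609.13921.

\bibitem[CG]{CG} T. Coates and A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre},
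Ann. of Math. 165 (2007).

\bibitem[CGT]{CGT} T. Coates, A. Givental and H.-H. Tseng, \emph{Virasoro constraints for toric
bundles}, Forum Math. Pi 12 (2024).

\bibitem[DW]{DW} R. Dijkgraaf and E. Witten, \emph{Mean field theory, topological field theory,
and multi-matrix models}, Nuclear Phys. B 342 (1990).

\bibitem[FP]{FP} C. Faber and R. Pandharipande, \emph{Hodge integrals and Gromov--Witten
theory}, Invent. Math. 139 (2000).

\bibitem[FL]{FL} H. Fan and Y.-P. Lee, \emph{Towards a quantum Lefschetz hyperplane theorem in
all genera}, arXiv:1712.03573.

\bibitem[G1]{G1} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res.
Not. (1996), no. 13.

\bibitem[G2]{G2} A. Givental, \emph{Gromov--Witten invariants and quantization of quadratic
Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem[G3]{G3} A. Givental, \emph{Symplectic geometry of Frobenius structures}, in Frobenius
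Manifolds, Aspects Math. E36, Vieweg, 2004.

\bibitem[GP]{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes},
Invent. Math. 135 (1999).

\bibitem[Gu]{Gu} J. Gu\'er\'e, \emph{Hodge--Gromov--Witten theory}, \'Epijournal G\'eom.
Alg\'ebrique 10 (2026), Art. 3; arXiv:1908.11409.

\bibitem[GJR]{GJR} S. Guo, F. Janda and Y. Ruan, \emph{Structure of higher genus Gromov--Witten
invariants of quintic $3$-folds}, arXiv:1812.11908.

\bibitem[KKP]{KKP} B. Kim, A. Kresch and T. Pantev, \emph{Functoriality in intersection theory
and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).

\bibitem[KM]{KM} M. Kontsevich and Yu. Manin, \emph{Relations between the correlators of the
topological sigma-model coupled to gravity}, Comm. Math. Phys. 196 (1998).

\bibitem[Mu]{Mu} D. Mumford, \emph{Towards an enumerative geometry of the moduli space of
curves}, in Arithmetic and Geometry II, Birkh\"auser, 1983.

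\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, \emph{Relations on $\M_{g,n}$
via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Wu]{Wu} L. Wu, \emph{A remark on Gromov--Witten invariants of quintic threefold},
Adv. Math. 326 (2018).

\bibitem[YY]{YY} S. Yamaguchi and S.-T. Yau, \emph{Topological string partition functions as
polynomials}, J. High Energy Phys. (2004), no. 7, 047.

\bibitem[ZZ]{ZZ} D. Zagier and A. Zinger, \emph{Some properties of hypergeometric series
associated with mirror symmetry}, Fields Inst. Commun. 54, 2008.

\bibitem[Zi]{Zi} A. Zinger, \emph{The reduced genus $1$ Gromov--Witten invariants of
Calabi--Yau hypersurfaces}, J. Amer. Math. Soc. 22 (2009).

\end{thebibliography}
\end{document}
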